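# Ornstein's non-inequality without the parity condition, and on all homogeneous groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the anisotropic Ornstein conjecture of Kazaniecki, Stolyarov and Wojciechowski: an $L^1$ inequality between differential operators of the same mixed homogeneity holds only when it is algebraically trivial. More generally, we prove this on every homogeneous Lie group, for systems with variable coefficients and for nonlinear integrands. As an application, we determine which partial derivatives are controlled in $L^1$ by an arbitrary anisotropic Sobolev norm. We also show that the conjectured quantitative form of the theorem, blow-up of the $L^p$ constant at the rate $(p-1)^{-1}$, is false.

## 1. Introduction

### Known results

Fix weights $\gamma_1,\dots,\gamma_d>0$ and write $[\alpha]=\sum_j\gamma_j\alpha_j$. An operator $\sum_{[\alpha]=k}c_\alpha\partial^\alpha$ is called *homogeneous of degree $k$*. For operators $T_1,\dots,T_\ell$ that are homogeneous of the same degree $k>0$, consider the inequality

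$$\|T_1f\|_1\le C\sum_{j=2}^{\ell}\|T_jf\|_1,\qquad f\in C_c^\infty(\mathbb R^d).\tag{1}$$

- For equal weights, Ornstein [O] proved that (1) forces $T_1\in\operatorname{span}(T_2,\dots,T_\ell)$. Conti, Faraco and Maggi [CFM] related this to rank-one convexity.
- Still for equal weights, Kirchheim and Kristensen [KK] extended the theorem to systems with locally integrable coefficients and to nonlinear integrands.
- Kazaniecki, Stolyarov and Wojciechowski conjectured Ornstein's conclusion for arbitrary weights [KSW, Conjecture 1]. Their main theorem proves it when the orders $|\alpha|$ of all the monomials involved have the same parity.
- Kazaniecki and Wojciechowski [KW] treated some cases of mixed parity, with quantitative bounds. There each $T_j$ is a single monomial, and the multi-indices satisfy an additional separation or congruence condition.

To my knowledge the conjecture has remained open, and no general theorem of this kind was known on noncommutative nilpotent groups.

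### New results

Throughout, coefficients and test functions take values in the same field $\mathbb K\in\{\mathbb R,\mathbb C\}$.

**Theorem 1 (the anisotropic Ornstein conjecture).** *For arbitrary positive weights, (1) holds if and only if $T_1=\sum_{j\ge2}c_jT_j$ for some scalars with $|c_j|\le C$.*

For example, $\|\partial_1^4\partial_2^2f\|_1$ is not controlled by
$$\|\partial_1^8f\|_1+\|\partial_1^6\partial_2f\|_1+\|\partial_1^2\partial_2^3f\|_1+\|\partial_2^4f\|_1 .$$
This case satisfies the hypotheses of none of the theorems above.

Theorem 1 is the abelian, scalar, linear case of our main result. Let $\mathfrak g$ be a real Lie algebra with a basis $X_1,\dots,X_d$ and weights $0<\gamma_1\le\dots\le\gamma_d$, such that the maps $\delta_r:X_j\mapsto r^{\gamma_j}X_j$, $r>0$, are automorphisms. The corresponding simply connected group $G$ is a *homogeneous group*. Examples are $\mathbb R^d$ with any positive weights, the Heisenberg groups, and all Carnot groups.

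Regard the $X_j$ as left-invariant vector fields and put $X^\alpha=X_1^{\alpha_1}\cdots X_d^{\alpha_d}$. The $X^\alpha$ with $[\alpha]=k$ form a basis of the left-invariant differential operators that are homogeneous of degree $k$. Fix degrees $k_1,\dots,k_N>0$, and for $u=(u_1,\dots,u_N)$ set

$$\mathcal I=\{(i,\alpha):1\le i\le N,\ [\alpha]=k_i\},\qquad E=\mathbb R^{\mathcal I},\qquad Du=(X^\alpha u_i)_{(i,\alpha)\in\mathcal I}.$$

We call $V:E\to\mathbb R$ *one-homogeneous* if $V(te)=tV(e)$ for all $t\ge0$.

**Theorem 2 (main theorem).** *Let $G$ be a homogeneous group, and let $V:E\to\mathbb R$ be continuous and one-homogeneous. Then*
$$\int_GV(Du)\,dx\ge0\quad\text{for all }u\in C_c^\infty(G;\mathbb R^N)\tag{2}$$
*if and only if $V\ge\lambda$ on $E$ for some linear functional $\lambda$. In particular, if $V$ is even, then (2) holds if and only if $V\ge0$.*

Next let $\Omega\subset G$ be open, and let $Y,Y'$ be finite-dimensional normed spaces over $\mathbb K$. Consider

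$$\mathcal Au=\sum_i\sum_{[\alpha]\le k_i}a_{i\alpha}(x)X^\alpha u_i,\qquad \mathcal Bu=\sum_i\sum_{[\alpha]\le k_i}b_{i\alpha}(x)X^\alpha u_i,$$

where $a_{i\alpha}\in L^1_{\rm loc}(\Omega;Y)$ and $b_{i\alpha}\in L^1_{\rm loc}(\Omega;Y')$. Write the principal parts, formed by the terms with $[\alpha]=k_i$, as $A(x)Du$ and $B(x)Du$.

**Theorem 3 (systems).** *Suppose that $\|\mathcal Bu\|_1\le C\|\mathcal Au\|_1$ for all $u\in C_c^\infty(\Omega;\mathbb K^N)$. Then for almost every $x$ there is a linear map $U(x):\operatorname{ran}A(x)\to Y'$ of norm at most $C$ with $B(x)=U(x)A(x)$. If there are no lower-order terms, the converse also holds.*

For instance, on the first Heisenberg group with horizontal fields $X_1,X_2$, the norm $\|[X_1,X_2]f\|_1$ is not controlled by
$$\|X_1^2f\|_1+\|X_2^2f\|_1+\|(X_1X_2+X_2X_1)f\|_1+\|X_1f\|_1+\|X_2f\|_1+\|f\|_1 .$$

The next result has no homogeneity assumption. A set $S\subset\mathbb N_0^d$ is a *lower set* if it contains, together with any multi-index, all coordinatewise smaller ones. Finite lower sets define the general anisotropic Sobolev norms.

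**Theorem 4.** *Let $S\subset\mathbb N_0^d$ be a finite lower set and let $\beta\in\mathbb N_0^d$. The following are equivalent.*

*(i) There is $C$ such that $\|\partial^\beta f\|_1\le C\sum_{\alpha\in S}\|\partial^\alpha f\|_1$ for all $f\in C_c^\infty(\mathbb R^d)$.*

*(ii) There are a set $J\subset\{1,\dots,d\}$, possibly empty, and a point*
$$z\in\operatorname{conv}\{\alpha\in S:\ \alpha_j=\beta_j\text{ for all }j\notin J\}$$
*such that $z_j>\beta_j$ for all $j\in J$.*

Condition (ii) is modelled on Boman's criterion for the supremum norm [B]. Its sufficiency is routine. The new part is its necessity in $L^1$.

Finally, [KSW, Conjecture 4] predicts that whenever $T_1\notin\operatorname{span}(T_2,\dots,T_\ell)$, the best constant in $\|T_1f\|_p^p\le c_p\sum_{j\geq 2}\|T_jf\|_p^p$ satisfies $c_p\gtrsim(p-1)^{-1}$ as $p\to1$. Lower bounds for particular operators are given in [KSW] and by Cassese [C]. The conjecture is false, even for equal weights.

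**Theorem 5.** *There is an absolute constant $C$ such that, for $1<p\le2$ and $f\in C_c^\infty(\mathbb R^3)$,*
$$\|\Delta f\|_p\le\frac{C}{\sqrt{p-1}}\,\Big\|\nabla^2f-\tfrac13(\Delta f)\,\mathrm{Id}\Big\|_p .$$

The entries of the trace-free Hessian annihilate $|x|^2$, so $\Delta$ is not in their span. Nevertheless, $c_p=O((p-1)^{-1/2})$ in this example. I do not claim that the exponent $1/2$ is optimal.

### Method

As in [KK] and [KSW], we pass to a quasiconvex envelope. Those papers use a spanning set of directions along which the envelope is convex. Plane waves provide such directions only under the parity condition.

The new idea is that one direction at a time suffices. A blow-up, taken from [KK, Lemma 3.2], removes the dependence on a convex direction. It preserves full quasiconvexity, and not only directional convexity. We may then use test functions that are arbitrarily large in the directions already removed. A lexicographic rescaling, unrelated to the dilations $\delta_r$, produces one new convex direction. The same rescaling makes the vector fields commute in the limit.

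## 2. Proof of Theorem 2

Identify $G$ with $\mathbb R^d$ by exponential coordinates. We use the following standard facts [FS, Chapter 1].

- The group law is polynomial and the identity is $0$. Lebesgue measure is a Haar measure, and $|\delta_rO|=r^Q|O|$ with $Q=\sum_j\gamma_j$.
- $X^\alpha(f\circ\delta_r)=r^{[\alpha]}(X^\alpha f)\circ\delta_r$.
- There are polynomials $p_{jl}$ such that
$$X_j=\partial_j+\sum_{l>j}p_{jl}(x_1,\dots,x_{l-1})\,\partial_l .\tag{3}$$

For Theorem 1 alone, one can take $X_j=\partial_j$ and read the group law as addition.

By (3), $\int X_jf=0$ for every test function $f$. Since all $k_i>0$, it follows that
$$\int_G Du\,dx=0 .\tag{4}$$
This proves the "if" part of Theorem 2.

For $g\in G$ and $r>0$, define $u^{g,r}$ by $u_i^{g,r}(g\,\delta_ry)=r^{k_i}u_i(y)$. Then
$$(X^\alpha u_i^{g,r})(g\,\delta_ry)=r^{k_i-[\alpha]}X^\alpha u_i(y),\qquad (Du^{g,r})(g\,\delta_ry)=Du(y).\tag{5}$$

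Call a continuous function $F:E\to\mathbb R$ *quasiconvex* if
$$\int_G\big(F(e+Du)-F(e)\big)\,dx\ge0\quad\text{for all }e\in E,\ u\in C_c^\infty(G;\mathbb R^N).\tag{6}$$
Let $\mathcal Q$ be the class of Lipschitz, one-homogeneous, quasiconvex functions on $E$. By (4), adding a linear functional preserves $\mathcal Q$.

### 2.1. The envelope

Let $K=[0,1]^d$, with interior $K^\circ$. A *cell* is a set of the form $g\,\delta_rK$.

**Lemma 6.** *For all $\eta,\eta'>0$ there are finitely many disjoint cells in $K^\circ$, each of Euclidean diameter less than $\eta'$, whose union has measure at least $1-\eta$.*

*Proof.* Let $O\subset K^\circ$ be open and nonempty. Choose a compact set $P\subset O$ with $|P|\ge|O|/2$. For small $r$, every cell $g\,\delta_rK$ with $g\in P$ lies in $O$ and has diameter less than $\eta'$.

Fix such an $r$ and take a maximal disjoint family $\{g_j\delta_rK\}$ with $g_j\in P$. It is finite, because the cells have equal positive measure. By maximality, $P\subset\bigcup_jg_j\delta_r(KK^{-1})$. Hence these cells have total measure at least $c|O|$, where $c=(2|KK^{-1}|)^{-1}$.

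Removing them from $O$ leaves an open set of measure at most $(1-c)|O|$. Start from $O=K^\circ$ and repeat finitely many times. ∎

**Lemma 7.** *If $V$ is Lipschitz, one-homogeneous and satisfies (2), then there is $F\in\mathcal Q$ with $F\le V$.*

*Proof.* Let $L$ be the Lipschitz constant of $V$, and define
$$F(e)=\inf\Big\{\int_KV(e+Dv)\,dx:\ v\in C_c^\infty(K^\circ;\mathbb R^N)\Big\}.$$
Taking $v=0$ gives $F\le V$, and (2) gives $F(e)\ge-L|e|$. As a finite infimum of $L$-Lipschitz functions, $F$ is $L$-Lipschitz. Replacing $v$ by $tv$ shows that $F$ is one-homogeneous.

It remains to prove (6). By (5), we may assume that $\operatorname{supp}u\subset K^\circ$. Fix $\eta>0$. By Lemma 6, choose disjoint cells $K_j=g_j\delta_{r_j}K\subset K^\circ$ of total measure at least $1-\eta$, such that $|Du-Du(g_j)|\le\eta$ on $K_j$. Put $z_j=e+Du(g_j)$, and choose $v_j\in C_c^\infty(K^\circ;\mathbb R^N)$ with
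$$\int_KV(z_j+Dv_j)\le F(z_j)+\eta .$$

Let $v=u+\sum_jv_j^{g_j,r_j}$. By (5),
$$\int_{K_j}V(e+Dv)\le|K_j|\big(F(z_j)+\eta+L\eta\big)\le\int_{K_j}F(e+Du)+(1+2L)\eta|K_j| .$$
The rest of $K$ has measure at most $\eta$. There $Dv=Du$, and $V(e+Du)-F(e+Du)\le2L\sup|e+Du|$. Therefore
$$F(e)\le\int_KV(e+Dv)\le\int_KF(e+Du)+O(\eta).$$
Letting $\eta\to0$ gives (6). ∎

### 2.2. Finding one new convex direction

Let $q\ge0$ bound the degrees of the polynomials $p_{jl}$. Fix an integer $b>q+1$ that exceeds every entry of every multi-index occurring in $\mathcal I$, and put
$$w=(b,b^2,\dots,b^d).$$
By uniqueness of base-$b$ expansions, the map $\alpha\mapsto w\cdot\alpha$ is injective on these multi-indices.

Enumerate $\mathcal I$ so that $w\cdot\alpha$ is nondecreasing. Let $\mathbf e_1,\dots,\mathbf e_n$ be the corresponding basis of $E$, and write $e=\sum_m e_m\mathbf e_m$.

**Lemma 8.** *Let $1\le m\le n$. If $F\in\mathcal Q$ is independent of the coordinates $e_1,\dots,e_{m-1}$, then $F$ is convex in the coordinate $e_m$.*

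*Proof.* For $0<\varepsilon<1$, let $\sigma_\varepsilon x=(\varepsilon^{w_1}x_1,\dots,\varepsilon^{w_d}x_d)$. By (3), for smooth $\varphi$,
$$X_j(\varphi\circ\sigma_\varepsilon)=\varepsilon^{w_j}(X_{j,\varepsilon}\varphi)\circ\sigma_\varepsilon,\qquad X_{j,\varepsilon}=\partial_j+\sum_{l>j}\varepsilon^{w_l-w_j}p_{jl}(\sigma_\varepsilon^{-1}y)\,\partial_l .$$
The polynomial $p_{jl}$ involves only the first $l-1$ variables. So each monomial in the coefficient of $\partial_l$ carries a power of $\varepsilon$ with exponent at least
$$w_l-w_j-qw_{l-1}\ge(b-1-q)\,b^{l-1}>0 .$$
These coefficients therefore tend to $0$ locally uniformly, together with all their derivatives. Consequently, for every $\varphi\in C_c^\infty(\mathbb R^d)$ and every multi-index $\beta$,
$$\big(X^\beta(\varphi\circ\sigma_\varepsilon)\big)(\sigma_\varepsilon^{-1}y)=\varepsilon^{w\cdot\beta}\big(\partial^\beta\varphi(y)+o(1)\big)\tag{7}$$
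uniformly in $y$ as $\varepsilon\to0$. The left side vanishes for $y\notin\operatorname{supp}\varphi$.

Let $(i,\alpha)$ be the $m$-th element of $\mathcal I$, and fix a nonzero real test function $\varphi$. Let $u_\varepsilon$ have $i$-th component $\varepsilon^{-w\cdot\alpha}\,\varphi\circ\sigma_\varepsilon$ and all other components zero. By (7), the coordinates of $Du_\varepsilon(\sigma_\varepsilon^{-1}y)$ behave as follows.

- The $m$-th coordinate tends uniformly to $\psi=\partial^\alpha\varphi$.
- A later coordinate $(i',\beta)$ is zero if $i'\ne i$. If $i'=i$, then $w\cdot\beta>w\cdot\alpha$, so it tends uniformly to $0$.
- The earlier coordinates may blow up, but $F$ does not depend on them.

Insert $tu_\varepsilon$ in (6), where $t\in\mathbb R$. Substitute $y=\sigma_\varepsilon x$, divide by the constant Jacobian, and let $\varepsilon\to0$. We obtain
$$\int_{\mathbb R^d}\big(F(e+t\psi(y)\mathbf e_m)-F(e)\big)\,dy\ge0\qquad(e\in E,\ t\in\mathbb R).$$

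Thus, for fixed $e$, the function $h(s)=F(e+s\mathbf e_m)$ satisfies
$$\int_{\mathbb R^d}\big(h(s+t\psi(y))-h(s)\big)\,dy\ge0\qquad(s,t\in\mathbb R).$$
The same holds for its convolution $\tilde h$ with any nonnegative mollifier. Since $\alpha\ne0$, we have $\int\psi=0$. Dividing by $t^2$ and letting $t\to0$ therefore gives $\tilde h''(s)\int\psi^2\ge0$.

Finally, $\psi\not\equiv0$, because $\varphi$ is nonzero and compactly supported. So every $\tilde h$ is convex, and hence so is $h$. ∎

### 2.3. Removing a convex direction

**Lemma 9.** *Suppose that $F\in\mathcal Q$ is independent of $e_1,\dots,e_{m-1}$. Then there is $\tilde F\in\mathcal Q$, independent of $e_1,\dots,e_m$, such that*
$$F(e)\ge\tilde F(e)+F(\mathbf e_m)\,e_m\qquad(e\in E).$$

*Proof.* Let $L$ be the Lipschitz constant of $F$. For $t\ge0$ put
$$F^t(e)=F(e+t\mathbf e_m)-tF(\mathbf e_m).$$
By Lemma 8, the function $t\mapsto F^t(e)$ is convex. By homogeneity,
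$$|F^t(e)|=|F(e+t\mathbf e_m)-F(t\mathbf e_m)|\le L|e| .$$
A bounded convex function on $[0,\infty)$ is nonincreasing. Hence $F^\infty=\lim_{t\to\infty}F^t$ exists, and $F^\infty\le F^0=F$.

Each $F^t$ is $L$-Lipschitz, quasiconvex and independent of $e_1,\dots,e_{m-1}$. These properties pass to $F^\infty$. For (6), use dominated convergence with the majorant $L|Du|$.

For $c>0$ we have $F^t(ce)=cF^{t/c}(e)$, so $F^\infty$ is one-homogeneous. For $s\in\mathbb R$ and large $t$ we have $F^t(e+s\mathbf e_m)=F^{t+s}(e)+sF(\mathbf e_m)$. Hence
$$F^\infty(e+s\mathbf e_m)=F^\infty(e)+sF(\mathbf e_m).$$
The function $\tilde F(e)=F^\infty(e)-F(\mathbf e_m)e_m$ has all the required properties. ∎

### 2.4. Conclusion

Suppose first that $V$ is Lipschitz and satisfies (2). Lemma 7 gives $F_0\in\mathcal Q$ with $F_0\le V$. Applying Lemma 9 for $m=1,\dots,n$ gives constants $c_m$ and functions $F_m\in\mathcal Q$, independent of $e_1,\dots,e_m$, such that
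$$F_{m-1}(e)\ge F_m(e)+c_me_m .$$
The function $F_n$ is constant and one-homogeneous, so it is zero. Thus $V(e)\ge\sum_mc_me_m$.

Now let $V$ be merely continuous. For $j\geq1$, choose a Lipschitz function $V_j$ on the unit sphere with $V\le V_j\le V+1/j$, and extend it one-homogeneously. The extension is Lipschitz and satisfies (2), so $V_j\ge\lambda_j$ for some linear $\lambda_j$. The norms of the $\lambda_j$ are at most $1+\max_{|e|=1}|V(e)|$. Any limit point $\lambda$ of this sequence satisfies $V\ge\lambda$.

If $V$ is even, then $V\ge|\lambda|\ge0$. This proves Theorem 2. ∎

## 3. Proofs of Theorems 3 and 1

*Proof of Theorem 3.* We use the Lebesgue differentiation theorem on homogeneous groups, which follows from the maximal theorem in [FS, Chapter 2]. For almost every $g\in\Omega$, each coefficient $a$ of $\mathcal A$ or $\mathcal B$ satisfies
$$a(g\,\delta_ry)\to a(g)\quad\text{in }L^1_{\rm loc}(dy)\text{ as }r\to0 .$$

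Fix such a point $g$, and let $u\in C_c^\infty(G;\mathbb K^N)$. For small $r$, the function $u^{g,r}$ is supported in $\Omega$. By (5),
$$r^{-Q}\|\mathcal Au^{g,r}\|_1=\int\Big\|\sum_{i,\alpha}r^{k_i-[\alpha]}a_{i\alpha}(g\,\delta_ry)X^\alpha u_i(y)\Big\|\,dy\longrightarrow\int\|A(g)Du\|\,dy .$$
The same holds for $\mathcal B$. Hence the even one-homogeneous function
$$V(e)=C\|A(g)e\|-\|B(g)e\|$$
satisfies (2). If $\mathbb K=\mathbb C$, we regard $u$ here as having $2N$ real components.

Theorem 2 gives $\|B(g)e\|\le C\|A(g)e\|$ for all $e\in\mathbb K^{\mathcal I}$. So the map $U(g):A(g)e\mapsto B(g)e$ is well defined and $\mathbb K$-linear, with norm at most $C$. The converse follows by integrating the pointwise inequality. ∎

*Proof of Theorem 1.* Suppose that (1) holds. Apply Theorem 3 on $G=\mathbb R^d$ with $\mathcal B=T_1$ and $\mathcal A=(T_2,\dots,T_\ell)$, where $Y=\mathbb K^{\ell-1}$ carries the sum norm. By the Hahn–Banach theorem, $U$ extends to a functional on $Y$ of norm at most $C$. Its coefficients are the required $c_j$. The converse is the triangle inequality. ∎

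A pattern of homogeneity in the sense of [KSW] is a hyperplane $\{\gamma\cdot x=1\}$ with all $\gamma_j>0$. So Theorem 1 proves their Conjecture 1 in full.

## 4. Zero weights and the proof of Theorem 4

We first allow some of the weights to vanish. Split the variables as $(x,y)\in\mathbb R^{d'}\times\mathbb R^{d''}$, and give positive weights to $x$ only. For $k>0$, let
$$T_j=\sum_{[\alpha]=k}\partial_x^\alpha P_{j\alpha},$$
where the $P_{j\alpha}$ are arbitrary constant-coefficient differential operators in $y$. We allow $d''=0$; functions of $y$ are then scalars.

**Proposition 10.** *These operators satisfy (1) if and only if*
$$\Big\|\sum_\alpha P_{1\alpha}g_\alpha\Big\|_1\le C\sum_{j\ge2}\Big\|\sum_\alpha P_{j\alpha}g_\alpha\Big\|_1\tag{8}$$
*for all families $(g_\alpha)_{[\alpha]=k}$ in $C_c^\infty(\mathbb R^{d''})$.*

*Proof.* If (8) holds, apply it to $g_\alpha=\partial_x^\alpha f(x,\cdot)$ and integrate in $x$.

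Conversely, assume (1) and fix a family $(g_\beta)$. On real matrices $e=(e_{\beta\alpha})$, define the even one-homogeneous function
$$V(e)=C\sum_{j\ge2}\Big\|\sum_{\alpha,\beta}e_{\beta\alpha}P_{j\alpha}g_\beta\Big\|_1-\Big\|\sum_{\alpha,\beta}e_{\beta\alpha}P_{1\alpha}g_\beta\Big\|_1 .$$
Inequality (1) for $f(x,y)=\sum_\beta u_\beta(x)g_\beta(y)$ says exactly that $\int V(Du)\,dx\ge0$. By Theorem 2, $V\ge0$. Evaluating at the identity matrix gives (8). ∎

*Proof of Theorem 4, (i) ⇒ (ii).* Note that (i) forces $S\neq\emptyset$. We use induction on $d$, the case $d=0$ being trivial.

If $\operatorname{conv}S$ meets $\beta+(0,\infty)^d$, then (ii) holds with $J=\{1,\dots,d\}$. Otherwise, separate these two convex sets. This gives a nonzero vector $\gamma\in[0,\infty)^d$ with
$$\gamma\cdot\alpha\le k:=\gamma\cdot\beta\qquad(\alpha\in S).$$
Apply (i) to $f(r^{\gamma_1}x_1,\dots,r^{\gamma_d}x_d)$ and let $r\to\infty$. We get
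$$\|\partial^\beta f\|_1\le C\sum_{\alpha\in S,\ \gamma\cdot\alpha=k}\|\partial^\alpha f\|_1 .\tag{9}$$

Write $\alpha=(\alpha',\alpha'')$, where $\alpha''$ collects the $d''<d$ coordinates with $\gamma_j=0$. Let $S''=\{\alpha'':(\beta',\alpha'')\in S\}$. This is again a finite lower set. We claim that
$$\|\partial^{\beta''}g\|_1\le C\sum_{\alpha''\in S''}\|\partial^{\alpha''}g\|_1,\qquad g\in C_c^\infty(\mathbb R^{d''}).$$

If $k>0$, apply Proposition 10 to (9), with $g_{\beta'}=g$ and all other $g_{\alpha'}$ equal to zero. If $k=0$, then $\alpha'=\beta'=0$ in every term of (9), and it suffices to take $f=\varphi(x)g(y)$. This proves the claim.

The induction hypothesis gives $J$ and $z''$ for the pair $(S'',\beta'')$. The same $J$ and the point $z=(\beta',z'')$ satisfy (ii).

*Proof of (ii) ⇒ (i).* If $J=\emptyset$, then $\beta\in S$ and there is nothing to prove. Otherwise, consider $\big(\prod_{j\notin J}\partial_j^{\beta_j}\big)f$ as a function of the variables in $J$. Fubini's theorem then reduces the claim to the case $J=\{1,\dots,d\}$.

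Take $\chi\in C_c^\infty(\mathbb R)$ equal to $1$ near $0$. Put $\psi_0=\chi$ and $\psi_m(\xi)=\chi(2^{-m}\xi)-\chi(2^{1-m}\xi)$ for $m\ge1$. For $\nu\in\mathbb N_0^d$, let $\Pi_\nu$ be the Fourier multiplier with symbol $\prod_j\psi_{\nu_j}(\xi_j)$.

Given $\nu$, choose $\alpha\in S$ with $\nu\cdot\alpha\ge\nu\cdot z$; this is possible because $z\in\operatorname{conv}S$. Since $S$ is a lower set, we may assume that $\alpha_j=0$ whenever $\nu_j=0$. Each function $\psi_{\nu_j}(\xi_j)(i\xi_j)^{\beta_j-\alpha_j}$ is then $2^{\nu_j(\beta_j-\alpha_j)}$ times a dilate of one of finitely many $C_c^\infty$ functions. Young's inequality gives
$$\|\Pi_\nu\partial^\beta f\|_1\lesssim2^{\nu\cdot(\beta-\alpha)}\|\partial^\alpha f\|_1\le2^{-\nu\cdot(z-\beta)}\sum_{\tilde\alpha\in S}\|\partial^{\tilde\alpha}f\|_1 .$$
Since $z_j>\beta_j$ for all $j$, summing over $\nu$ proves (i). ∎

## 5. Proof of Theorem 5

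In this section $C$ denotes absolute constants, and matrices carry the Frobenius norm. We may assume that $f$ is real. Regard $f$ as a function on a sufficiently large flat torus with normalised measure.

Fix $\varepsilon,t>0$, and let $u(\cdot,s)=e^{(t-s)\Delta/2}f$ for $0\le s\le t$. Put
$$\tau=\tfrac13\Delta u,\qquad H=\nabla^2u-\tau\,\mathrm{Id},\qquad Z=(H,\varepsilon),\qquad\rho=|Z|,\qquad\theta=Z/\rho .$$
Thus $Z$ takes values in the Euclidean space of pairs consisting of a trace-free symmetric matrix and a real number. Decompose its spatial derivatives as
$$\partial_kZ=a_k\theta+R_k,\qquad R_k\perp\theta,\qquad|R|^2=\sum_k|R_k|^2 .$$

On that Euclidean space, the function
$$\Phi(H,\varepsilon)=\frac{3\det H}{|H|^2+\varepsilon^2}$$
is one-homogeneous and smooth away from the origin. It satisfies $|\Phi|\le C|H|$. Set $g=\tau-\Phi(Z)$.

**Step 1: the pointwise bound $|\nabla g|\le C|R|$.** Both sides are invariant under rotations of the coordinates. So at a given point we may assume that
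$$\theta=(\operatorname{diag}(\mu_1,\mu_2,\mu_3),\kappa),\qquad\sum_i\mu_i=0,\qquad\kappa^2+\sum_i\mu_i^2=1 .$$

Let $\{i,j,k\}=\{1,2,3\}$. The identity $\partial_k(\partial_i^2u)=\partial_i(\partial_i\partial_ku)$ reads
$$\partial_k\tau+a_k\mu_i+(R_k)_{ii}=(R_i)_{ik}.$$
The same holds with $j$ in place of $i$. Averaging and subtracting these two identities gives the first two bounds below. The third holds because the last coordinate of $Z$ is constant.
$$|\partial_k\tau-\tfrac12a_k\mu_k|\le2|R|,\qquad|a_k(\mu_i-\mu_j)|\le4|R|,\qquad|a_k\kappa|\le|R| .\tag{10}$$

Since $\mu_k=-\mu_i-\mu_j$, we have $1-6\mu_i\mu_j=\kappa^2+2(\mu_i-\mu_j)^2$. Euler's identity gives $\Phi'(\theta)\theta=\Phi(\theta)=3\mu_i\mu_j\mu_k$. Therefore
$$\partial_kg=\big(\partial_k\tau-\tfrac12a_k\mu_k\big)+\tfrac12a_k\mu_k\big(\kappa^2+2(\mu_i-\mu_j)^2\big)-\Phi'(\theta)R_k .$$
By (10), each of the three terms is bounded by $C|R|$.

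**Step 2: Itô's formula.** Let $W$ be Brownian motion on the torus, started from the uniform distribution. A subscript $s$ will denote evaluation at $(W_s,s)$. Since $(\partial_s+\frac12\Delta)u=0$, the processes $Z_s$ and $\tau_s$ are martingales. All integrands in the Itô formulas below are bounded, because $u$ is smooth and $\rho\ge\varepsilon$.

By Itô's formula, $\rho_s-\Gamma_s$ is a martingale, where
$$\Gamma_s=\int_0^s\frac{|R|^2}{2\rho}(W_r,r)\,dr .$$
By homogeneity, $\Phi''(Z)Z=0$ and $|\Phi''(Z)|\le C/\rho$. Hence
$$\big|\Phi''(Z)[\partial_kZ,\partial_kZ]\big|\le C|R_k|^2/\rho .$$
Put $M_s=\int_0^s\nabla g\cdot dW$ and $\rho^*=\sup_{s\le t}\rho_s$. Itô's formula and Step 1 now give
$$|g_t-g_0-M_t|\le C\,\Gamma_t,\qquad\langle M\rangle_t\le C\int_0^t\rho_s\,d\Gamma_s\le C\rho^*\Gamma_t .\tag{11}$$

**Step 3: $L^p$ estimates.** Since $\rho-\Gamma$ is a martingale, integration by parts gives
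$$\mathbb E\,\Gamma_t^p=p\,\mathbb E\int_0^t\Gamma_s^{p-1}\,d\rho_s=p\,\mathbb E\Big(\Gamma_t^{p-1}\rho_t-\int_0^t\rho_s\,d(\Gamma_s^{p-1})\Big)\le p\,\mathbb E\big(\Gamma_t^{p-1}\rho_t\big).$$
By Hölder's inequality, $\|\Gamma_t\|_p\le p\|\rho_t\|_p$. Doob's inequality for the nonnegative submartingale $\rho_s$ gives $\|\rho^*\|_p\le\frac p{p-1}\|\rho_t\|_p$.

The Burkholder–Davis–Gundy inequality $\|M_t\|_p\le C\|\langle M\rangle_t^{1/2}\|_p$ holds with a constant independent of $p\in[1,2]$; see [RY, Chapter IV, §4]. With (11) and the Cauchy–Schwarz inequality, it yields
$$\|M_t\|_p\le C\|\rho^*\|_p^{1/2}\|\Gamma_t\|_p^{1/2}\le\frac C{\sqrt{p-1}}\|\rho_t\|_p .$$
Since $|\tau_t|\le|g_t|+C\rho_t$, we conclude that
$$\|\tau_t\|_p\le\|g_0\|_p+\frac C{\sqrt{p-1}}\|\rho_t\|_p .$$

The point $W_t$ is uniformly distributed and $u(\cdot,t)=f$. Hence
$$\|\tau_t\|_p=\tfrac13\|\Delta f\|_p,\qquad\|\rho_t\|_p\le\big\|\nabla^2f-\tfrac13(\Delta f)\,\mathrm{Id}\big\|_p+\varepsilon .$$
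Finally, $|g_0|\le C\|\nabla^2e^{t\Delta/2}f\|_\infty$, which tends to $0$ as $t\to\infty$. Letting $t\to\infty$ and $\varepsilon\to0$ proves the theorem. ∎

## 6. The route proposed in [KSW]

In [KSW], Conjecture 1 is reduced to Conjecture 2. The latter asserts that an even, Lipschitz, one-homogeneous function on $\mathbb C^d$ that is subharmonic in each variable must be nonnegative. This assertion is false, so Theorem 1 could not have been obtained that way.

On $\mathbb C^2$, let $N_a(z,\zeta)=(a|z+\zeta|^2+|z-\zeta|^2)^{1/2}$. This is a Hermitian norm in which both coordinate vectors have squared length $a+1$. Away from the origin, its Laplacian in either variable therefore lies between $(a+1)/N_a$ and $2(a+1)/N_a$.

Put $F=N_{64}-2N_1$. Since $N_{64}\le8N_1$, both partial Laplacians of $F$ are at least $(65/8-8)/N_1>0$ away from the origin. On each coordinate axis, $F$ equals $\sqrt{65}-2\sqrt2$ times the modulus of the coordinate, so it is subharmonic there too. Thus $F$ satisfies the hypotheses of Conjecture 2, but $F(1,-1)=-2$.
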